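# Optimal power for independence testing via permutation tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the power that can be achieved when testing the independence of two random elements from $n$ independent pairs. Let $g$ be the difference between the joint density and the product of its marginals. We show that if the joint density is uniformly within a factor $1+o(1)$ of a given product density, then the problem is equivalent to detecting $g$ in Gaussian white noise. Every power function available in white noise is matched up to $o(1)$, at all alternatives simultaneously, by an exactly valid permutation test that uses $1+o(1)$ times as much data. No test can do better, even if it is given the marginals. The bounds are non-asymptotic and involve no smoothness, dimension or entropy conditions. We deduce that permutation tests attain the asymptotic minimax power, adaptively over unknown marginals, in Hölder classes of every positive order and for every notion of separation. We also prove that sampling and white noise are equivalent in the same sense for all decision problems with moderately many actions.

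## 1. Introduction

Permutation tests are the standard way to test independence without modelling the marginal distributions. Their level is guaranteed at every sample size by a symmetry argument. Their power is much harder to understand, because the critical value is random and depends on the whole sample.

The minimax theory of independence testing goes back to Ingster (1989). Berrett, Kontoyiannis and Samworth (2021) showed that a permutation test based on a $U$-statistic attains the optimal $L^2$ separation rate over many Sobolev-type ellipsoids on general measure spaces. Related rates were obtained by Li and Yuan (2019), Albert et al. (2022) and Kim, Balakrishnan and Wasserman (2022). These results locate the detection threshold up to constant factors, which leaves the power at a given sample size undetermined.

More precise results have been proved one statistic or one class at a time. Hoeffding (1952) and Romano (1989) give conditions under which a permutation test has the same limiting power as the test that uses the true critical value; see Kim and Kim (2026) for a recent development. Berrett et al. (2021, Section 6) approximate the power function of their own test for the Fourier basis on $[0,1]^2$. Even for the simpler problem of testing uniformity of a multinomial distribution, the sharp minimax risk has required a dedicated analysis (Kipnis, 2026). Two general questions remain. What is the best power that an independence test can have? And how much of it is lost by not knowing the marginals and permuting instead?

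Far more is known about detecting a signal in Gaussian white noise. Exact power functions and detection boundaries are available there for smooth, sparse and low-rank signals (Ermakov, 1990; Ingster and Suslina, 2003; El Alaoui and Jordan, 2018), and there is a growing theory for arbitrary signal sets (Addario-Berry et al., 2010; Abdalla, Paouris and Vershynin, 2026). The usual bridge to sampling models is Le Cam equivalence (Nussbaum, 1996; Brown et al., 2004; Ray and Schmidt-Hieber, 2018). It requires substantial smoothness, and already in one dimension it fails at Hölder smoothness $1/2$ (Brown and Zhang, 1998). It also says nothing about permutation tests.

In this paper we answer both questions for all alternatives whose density, relative to a product measure, lies within $\eta$ of one. Theorem 1 in Section 3 shows that every white noise test is matched by a permutation test. Theorem 3 in Section 4 shows that every test based on the sample is matched by a white noise test. In both directions the relative loss in sample size and the additive loss in power are $O(\eta^{1/3})$, with a universal constant. The sample spaces, the level and $n$ are arbitrary. Theorem 5 extends the comparison to other decision problems. Section 5 removes the restriction to a small neighbourhood for classes that are totally bounded in the supremum norm, and Section 6 gives explicit optimal power functions. Section 7 discusses limitations, and the proofs are in Section 8.

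The proofs are based on Lindeberg's replacement method (Chatterjee, 2006). That method has been used to prove universality of mutual information across noise channels (Korada and Montanari, 2011; Deshpande, Abbe and Montanari, 2017), and Kunisky (2025) obtains universality for low-degree second moments. A direct application here gives an error of order $n\int|g|^3$, which diverges in many problems of interest. Our first idea is to bound the replacement error by a small multiple of the rate at which the Gaussian experiment gains information, a quantity akin to the one in the I-MMSE formula of Guo, Shamai and Verdú (2005). The error can then be paid for with a few more observations, however large it is. Our second idea is to apply the replacement directly to the optimal power among tests that condition on the unpaired data. This avoids any limit theorem for permutation distributions.

*Notation.* We write $[n]=\{1,\dots,n\}$, $x_+=\max(x,0)$, $S_n$ for the permutations of $[n]$, and $(p\otimes q)(x,y)=p(x)q(y)$. For functions, $\|\cdot\|_\infty$ is the essential supremum norm. The standard normal distribution function is $\Phi$, and $z_\alpha=\Phi^{-1}(1-\alpha)$. A *prior* is a finitely supported probability distribution. Tests take values in $[0,1]$, and the infimum of a power function over an empty set is 1.

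## 2. Problem set-up and preliminaries

Let $(\mathcal X,\mu_X)$ and $(\mathcal Y,\mu_Y)$ be arbitrary probability spaces, let $\mu=\mu_X\otimes\mu_Y$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and norm of $L^2(\mu)$. We observe independent and identically distributed pairs $(X_1,Y_1),\dots,(X_n,Y_n)$. The null hypothesis is that their common law is a product measure, with no restriction on the marginals.

If the common law has density $f$ with respect to $\mu$, we write $\mathbb E_f$ for expectation and $f_X,f_Y$ for the marginal densities. The *interaction* of $f$ is
$$g_f=f-f_X\otimes f_Y .$$
Its squared norm is the dependence measure $D(f)$ of Berrett et al. (2021). It has *zero marginals*, meaning that it integrates to zero in each variable separately. Our basic class of alternatives is
$$\mathcal F_\eta=\{f \text{ a density}:\ \|f-1\|_\infty\le\eta\}.$$
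Members of $\mathcal F_\eta$, and their marginals, may be arbitrarily irregular. The reference marginals $\mu_X,\mu_Y$ may be discrete, continuous or infinite-dimensional, and may change with $n$.

Following Lehmann and Stein (1949) and Lehmann and Romano (2005, Section 5.8), a *level-$\alpha$ permutation test* is a test $\psi$ satisfying
$$\frac1{n!}\sum_{\sigma\in S_n}\psi\big((x_1,y_{\sigma(1)}),\dots,(x_n,y_{\sigma(n)})\big)\le\alpha\qquad\text{for all }x\in\mathcal X^n,\ y\in\mathcal Y^n. \tag{1}$$
Such a test has level $\alpha$ under every product distribution. If the analogue of (1) holds for a subgroup of $S_n$, then (1) holds too.

In the *white noise experiment* of length $t$ with signal $g\in L^2(\mu)$, we observe a Gaussian process $Z_t=(Z_t(h))_{h\in L^2(\mu)}$ with mean $t\langle g,h\rangle$ and covariance $t\langle h,h'\rangle$. We write $\mathbb E^t_g$ for expectation. The likelihood ratio with respect to the zero signal is
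$$\Lambda_t(g)=\exp\{Z_t(g)-t\|g\|^2/2\}.$$
A test $\Psi$ has level $\alpha$ if $\mathbb E_0^t\Psi\le\alpha$. The minimax power against a set $G\subseteq L^2(\mu)$ is
$$\Gamma_t(G,\alpha)=\max_{\Psi:\,\mathbb E_0^t\Psi\le\alpha}\ \inf_{g\in G}\mathbb E_g^t\Psi .$$
An observation of length $t+t'$ is equivalent to two independent observations of lengths $t$ and $t'$. In particular, $\Gamma_t$ is non-decreasing in $t$.

## 3. Upper bounds

Our first main result says that permutation tests can reproduce any Gaussian power function.

**Theorem 1.** *Let $n\in\mathbb N$, $\alpha,\delta\in(0,1)$ and $\eta\le\delta^3/800$. For every level-$\alpha$ test $\Psi$ in the white noise experiment of length $(1-\delta)n$, there is a level-$\alpha$ permutation test $\psi$ based on $n$ observations such that*
$$\mathbb E_f\psi\ \ge\ \mathbb E^{(1-\delta)n}_{g_f}\Psi-\delta\qquad\text{for all }f\in\mathcal F_\eta .$$

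One test $\psi$ serves for all $f$. Any adaptivity of $\Psi$, for example to unknown smoothness or sparsity, is therefore inherited by $\psi$. The bound depends on $f$ only through its interaction, so the unknown marginals do not enter.

Theorem 1 follows by the minimax theorem from a statement about an explicit test. Given a prior $\pi$ on $\mathcal F_\eta$, put
$$L_\pi=\sum_f\pi_f\prod_{i=1}^n f(X_i,Y_i).$$
Let $\psi_\pi$ reject when $L_\pi$ exceeds the $(1-\alpha)$-quantile of its permutation distribution, with randomisation at the quantile so that (1) is an equality.

**Proposition 2.** *Under the conditions of Theorem 1, for every prior $\pi$ on $\mathcal F_\eta$ and every level-$\alpha$ white noise test $\Psi$,*
$$\sum_f\pi_f\,\mathbb E_f\psi_\pi\ \ge\ \sum_f\pi_f\,\mathbb E^{(1-\delta)n}_{g_f}\Psi-\delta .$$

The exponent 3 arises as follows. We divide the sample into blocks of size $m$ and permute within blocks. Conditioning on the unpaired data costs one observation per block, a relative loss of $1/m$. We smooth the Neyman–Pearson rule on the logarithmic scale $1/m$, which costs $1/m$ in power. A block changes the log-likelihood by $O(m\eta)$, so on that scale it can be replaced by white noise with relative error $O(m^2\eta)$. Taking $m$ of order $\eta^{-1/3}$ balances the three terms.

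## 4. Lower bounds

The converse applies to all tests, including those that are valid only under the single null distribution $\mu$.

**Theorem 3.** *Let $n\in\mathbb N$, $\alpha,\delta\in(0,1)$ and $\eta\le\delta^3/800$. For every test $\psi$ based on $n$ observations with $\mathbb E_1\psi\le\alpha$, there is a level-$\alpha$ test $\Psi$ in the white noise experiment of length $(1+\delta)n$ such that*
$$\mathbb E^{(1+\delta)n}_{f-1}\Psi\ \ge\ \mathbb E_f\psi-\delta\qquad\text{for all }f\in\mathcal F_\eta .$$

When $f$ has marginals $\mu_X$ and $\mu_Y$ we have $g_f=f-1$, so the two theorems meet. For a class $\mathcal F$ of alternatives, let $\beta_n^{\rm perm}(\mathcal F,\alpha)$ be the supremum of $\inf_{f\in\mathcal F}\mathbb E_f\psi$ over level-$\alpha$ permutation tests. Let $\beta_n^{\rm oracle}(\mathcal F,\alpha)$ be the supremum over all tests with $\mathbb E_1\psi\le\alpha$. The minimax power over all valid independence tests lies between these two quantities.

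**Corollary 4.** *Let $\eta\le\delta^3/800$, let $G$ be any set of functions with zero marginals, and suppose that $\{1+g:g\in G\}\subseteq\mathcal F\subseteq\{f\in\mathcal F_\eta:g_f\in G\}$. Then*
$$\Gamma_{(1-\delta)n}(G,\alpha)-\delta\ \le\ \beta_n^{\rm perm}(\mathcal F,\alpha)\ \le\ \beta_n^{\rm oracle}(\mathcal F,\alpha)\ \le\ \Gamma_{(1+\delta)n}(G,\alpha)+\delta .$$

This is immediate from Theorems 1 and 3. Applying the theorems in succession also gives a statement with no reference to white noise. Any test that is told the marginals and uses $n$ observations is matched to within $2\delta$, at every $f\in\mathcal F_\eta$ with those marginals, by a permutation test that uses $\lceil(1+\delta)n/(1-\delta)\rceil$ observations.

The comparison between sampling and white noise extends beyond testing. The next result is a bound on the deficiency for problems with $K$ actions, in the sense of Torgersen (1991). It does not use the product structure of $\mu$. The white noise signal associated with $f$ is $f-1$.

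**Theorem 5.** *Let $n\in\mathbb N$, $K\ge2$, $\delta\in(0,1)$ and $\eta\le\delta^3/(800\log_2K)$.*

*(i) For every randomised rule with values in $[K]$ based on $n$ observations, there is a rule based on white noise of length $(1+\delta)n$ such that the laws of the two outputs are within $\delta$ in total variation for every $f\in\mathcal F_\eta$.*

*(ii) For every such rule based on white noise of length $(1-\delta)n$, there is a rule based on $n$ observations with the same property.*

The case $K=2$ covers tests between two arbitrary composite hypotheses in $\mathcal F_\eta$. Estimation of a bounded real functional is covered when $\eta\log n\to0$, by rounding to a grid of polynomially many points.

The next example shows that the adjustment of the sample size cannot be omitted, and that $\eta$ must tend to zero if $\delta$ is to do so.

**Example 6.** Let $\mathcal X=\{-1,1\}^M$ and $\mathcal Y=\{-1,1\}$ carry the uniform measures. Fix $\eta\in(0,1)$ and let $f_j(x,y)=1+\eta x_jy$ for $j\in[M]$. Put
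$$\kappa_\eta=\int f_j\log f_j\,d\mu=\tfrac12\{(1+\eta)\log(1+\eta)+(1-\eta)\log(1-\eta)\}>\eta^2/2 .$$
Let $n=\lceil b\log M\rceil$ with $1/\kappa_\eta<b<2/\eta^2$, and let $M\to\infty$. The test that rejects when $\max_j\prod_if_j(X_i,Y_i)\ge M/\alpha$ has level $\alpha$ under $\mu$ by Markov's inequality. Its power tends to one by the law of large numbers. In white noise of length $n$, the $M$ signals are orthogonal and $n\eta^2/\log M\to b\eta^2<2$. This is below the classical threshold for detecting one non-zero coordinate among $M$, so the minimax power tends to $\alpha$ (Ingster and Suslina, 2003).

## 5. Adaptation

We now allow marginals that are far from any fixed reference, and interactions that need not be small. For densities $p,q$ bounded away from zero and infinity, consider observing a Gaussian process with mean $t\langle g,h\rangle$ and covariance $t\int hh'\,(p\otimes q)\,d\mu$. This is the white noise experiment for the reference measure $(p\otimes q)\mu$, with signal $g/(p\otimes q)$. Let $\Gamma_t^{p,q}(G,\alpha)$ be its minimax power against $g\in G$.

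**(A1)** $\mathcal Q$ is a set of pairs $(p,q)$ of densities, bounded below by a common positive constant and totally bounded in $L^\infty(\mu_X)\times L^\infty(\mu_Y)$. The set $\mathcal K\subseteq L^\infty(\mu)$ is totally bounded, and its members have zero marginals.

**Theorem 7.** *Assume (A1) and let $\alpha,\epsilon\in(0,1)$. There is $n_0=n_0(\alpha,\epsilon,\mathcal Q,\mathcal K)$ such that the following hold for all $n\ge n_0$ and all $G\subseteq\mathcal K$, with infima taken over those $g\in G$ for which $p\otimes q+g\ge0$.*

*(i) There is a level-$\alpha$ permutation test $\psi$ such that*
$$\inf_{g}\mathbb E_{p\otimes q+g}\,\psi\ \ge\ \Gamma^{p,q}_{(1-\epsilon)n}(G,\alpha)-\epsilon\qquad\text{for every }(p,q)\in\mathcal Q .$$

*(ii) If $(p,q)\in\mathcal Q$ and $\psi$ is any test with $\mathbb E_{p\otimes q}\psi\le\alpha$, then*
$$\inf_{g}\mathbb E_{p\otimes q+g}\,\psi\ \le\ \Gamma^{p,q}_{(1+\epsilon)n}(G,\alpha)+\epsilon .$$

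Thus a single permutation test attains, for each pair of marginals, the asymptotic minimax power of an oracle who knows that pair. By the Arzelà–Ascoli theorem, Hölder balls of any positive order on a cube of any fixed dimension are totally bounded. The set $G$ is arbitrary and may depend on $n$. It can express separation in any norm, a shape constraint, or a union of smoothness classes.

## 6. Power function

Known Gaussian results now give optimal power functions for independence testing directly. We give two examples.

**Example 8 (ellipsoids).** Take orthonormal bases of $L^2(\mu_X)$ and $L^2(\mu_Y)$ that contain the constant function, and let $(e_\lambda)$ be the products of their non-constant members. As in Berrett et al. (2021), consider
$$G_n=\Big\{\sum_\lambda a_\lambda e_\lambda:\ \sum_\lambda\theta_\lambda^2a_\lambda^2\le r^2,\ \sum_\lambda a_\lambda^2\ge\rho_n^2\Big\}.$$
Suppose that $\sum_\lambda\|e_\lambda\|_\infty^2/\theta_\lambda^2<\infty$. By Cauchy–Schwarz, the ellipsoid is then totally bounded in $L^\infty(\mu)$. Let $a^*$ minimise $\sum_\lambda a_\lambda^4$ over $G_n$, and put $u_n^2=\frac{n^2}2\sum_\lambda(a^*_\lambda)^4$. If $u_n$ is bounded and $\max_\lambda(a_\lambda^*)^4/\sum_\lambda(a_\lambda^*)^4\to0$, then for each $c>0$,
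$$\Gamma_{cn}(G_n,\alpha)=\Phi(cu_n-z_\alpha)+o(1)$$
(Ermakov, 1990; Ingster, Sapatinas and Suslina, 2012, Theorem 4.1). Apply Theorem 7 with any admissible $\mathcal Q$ that contains $(1,1)$. The minimax power when the marginals are $\mu_X,\mu_Y$ is $\Phi(u_n-z_\alpha)+o(1)$, and it is attained by a permutation test that is simultaneously optimal for every other pair in $\mathcal Q$.

**Example 9 (a latent factor in a sparse table).** Let $\mathcal X=\mathcal Y=[M]\times\{-1,1\}$ with the uniform measures. Let $G$ consist of the functions
$$g\big((i,u),(j,w)\big)=\varepsilon\,a_ib_j\,uw,\qquad a,b\in\{-1,1\}^M .$$
Let $\mathcal F=\{f\in\mathcal F_\eta:g_f\in G\}$, and suppose that $M\to\infty$, $\varepsilon\le\eta\to0$ and $n\varepsilon^2/M\to\lambda$. Since $\varepsilon$ may decrease arbitrarily slowly, almost all of the $4M^2$ cells may be empty.

The white noise experiment of length $n$ reduces to observing the matrix $(n\varepsilon^2/M^2)^{1/2}ab^\top$ plus independent standard Gaussian entries. By symmetry, the uniform prior on $(a,b)$ is least favourable. For $\lambda<1$, El Alaoui and Jordan (2018) show that the log-likelihood ratio converges to $N(-\sigma^2/2,\sigma^2)$ under the null and to $N(\sigma^2/2,\sigma^2)$ under the alternative, where $\sigma^2=-\frac12\log(1-\lambda^2)$. For $\lambda>1$, the largest singular value gives a consistent test (Benaych-Georges and Nadakuditi, 2012). By Corollary 4, both $\beta_n^{\rm perm}(\mathcal F,\alpha)$ and $\beta_n^{\rm oracle}(\mathcal F,\alpha)$ converge to
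$$\Phi\Big(\sqrt{-\tfrac12\log(1-\lambda^2)}-z_\alpha\Big)\quad\text{if }\lambda<1,\qquad\text{and to }1\quad\text{if }\lambda>1 .$$

## 7. Discussion and outlook

For uniformly weak dependence, our results show that permutation calibration is asymptotically free and that the optimal power is a Gaussian quantity. Two-sample testing with random group sizes is the special case $\mathcal Y=\{0,1\}$. Goodness-of-fit testing is covered by Theorem 5.

The results have three limitations. First, we need either control in the supremum norm or the compactness in (A1). Example 6 shows that some such condition is necessary, but we do not identify the optimal power when the marginals are merely bounded and cannot be estimated uniformly. Second, $\psi_\pi$ is explicit, but the test in Theorem 1 comes from a minimax argument, and we make no claim about computational cost. Third, we do not know the best dependence of $\delta$ on $\eta$. We have not tried to optimise the constant 800.

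## 8. Proofs of main results

Throughout, $\mathbb E$ without subscripts refers to the following *reference law*. The pairs $(X_l,Y_l)$, $l\ge1$, are independent with law $\mu$, and $Z$ is independent of them with zero signal. We realise $Z$ so that each $t\mapsto Z_t(h)$ is a Brownian motion. Then $\Lambda_t(g)$ is a martingale with $d\Lambda_t(g)=\Lambda_t(g)\,dZ_t(g)$. For $f\in\mathcal F_\eta$ we use versions with values in $[1-\eta,1+\eta]$ everywhere.

We need three standard facts.

**(F1) Minimax theorem** (Sion, 1958). Let $\mathcal T$ be a convex weak*-compact subset of $L^\infty(P)^K$, and let $(A_\theta)$ be a uniformly bounded family of weak*-continuous affine functionals on $\mathcal T$. Then
$$\max_{\tau\in\mathcal T}\inf_\theta A_\theta(\tau)=\inf_{\pi}\max_{\tau\in\mathcal T}\sum_\theta\pi_\theta A_\theta(\tau),$$
where $\pi$ ranges over priors.

**(F2) Neyman–Pearson lemma.** For integrable $L\ge0$ and a $\sigma$-field $\mathcal S$,
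$$\max_{\psi:\,\mathbb E(\psi|\mathcal S)\le\alpha}\mathbb E(\psi L)=\mathbb E\min_{c\ge0}\big[\alpha c+\mathbb E\{(L-c)_+\mid\mathcal S\}\big].$$
The maximum is attained by rejecting when $L$ exceeds its conditional $(1-\alpha)$-quantile, with randomisation at the quantile.

**(F3) Total variation bounds.** If $f\in\mathcal F_\eta$ and $n\eta^2\le1$, then the laws of $n$ observations from $f$ and from $1$ are within $\frac12\{(1+\eta^2)^n-1\}^{1/2}\le\sqrt n\,\eta$ in total variation. The laws of $Z_t$ with signals $g$ and $0$ are within $\sqrt t\,\|g\|/2$.

### 8.1 Two lemmas

In our applications, $J_k(t)$ below is the value of a decision problem given $k$ units of data and white noise of length $t$.

**Lemma 10.** *Let $\delta\in(0,1)$, $\gamma>0$ and let $n\ge40/\delta^3$ be an integer. Let $J_0,J_1,\ldots:[0,\infty)\to[0,1]$ be non-decreasing functions with a common Lipschitz constant.*

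*(a) If $J_{k+1}-J_k\ge\gamma J_k'$ almost everywhere for every $k$, then $J_n(0)\ge J_0\big((1-\delta/4)\gamma n\big)-\delta/2$.*

*(b) If $0\le J_{k+1}-J_k\le\gamma J_k'$ almost everywhere for every $k$, then $J_n(0)\le J_0\big((1+\delta/4)\gamma n\big)+\delta/2$.*

*Proof.* For $r>0$ and $s\in[0,r]$, put
$$H(s)=\sum_{k\ge0}\frac{e^{-s}s^k}{k!}J_k\big(\gamma(r-s)\big).$$
This function is Lipschitz, and for almost every $s$,
$$H'(s)=\sum_{k\ge0}\frac{e^{-s}s^k}{k!}\,(J_{k+1}-J_k-\gamma J_k')\big(\gamma(r-s)\big).$$
Moreover $H(0)=J_0(\gamma r)$ and $H(r)=\mathbb EJ_R(0)$, where $R$ is Poisson with mean $r$. In both cases $J_k(0)$ is non-decreasing in $k$, by continuity.

For (a), take $r=(1-\delta/4)n$. Then $J_0(\gamma r)\le\mathbb EJ_R(0)\le J_n(0)+\mathbb P(R>n)$. For (b), take $r=(1+\delta/4)n$. Then $J_0(\gamma r)\ge\mathbb EJ_R(0)\ge J_n(0)-\mathbb P(R<n)$. By Chebyshev's inequality, each of these probabilities is at most $20/(\delta^2n)\le\delta/2$. ∎

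Fix an integer $m\ge3$. For $x\in(0,\infty)^K$ and $v\in\mathbb R^K$, let $N(x)=(\sum_ix_i^m)^{1/m}$ and $x^{\tau v}=(x_i(1+\tau v_i))_{i\le K}$, and define
$$Q(x,v)=\frac{d^2}{d\tau^2}N(x^{\tau v})\Big|_{\tau=0}.$$
Differentiation gives
$$Q(x,v)=\frac{m-1}2\,N(x)\sum_{i,j}w_iw_j(v_i-v_j)^2,\qquad w_i=\frac{x_i^m}{N(x)^m}. \tag{2}$$

**Lemma 11.** *(a) If $\max_i|v_i|\le\eta\le1/2$, then for $\tau\in[0,1]$,*
$$e^{-12m\eta}Q(x,v)\le\frac{d^2}{d\tau^2}N(x^{\tau v})\le e^{12m\eta}Q(x,v).$$

*(b) Let $(g_\theta)$ be a finite family in $L^2(\mu)$, and let $(a_{i\theta})$ be a non-negative matrix with no zero row. Put*
$$x_i(t)=\sum_\theta a_{i\theta}\Lambda_t(g_\theta),\qquad v_i(t,\cdot)=\frac1{x_i(t)}\sum_\theta a_{i\theta}\Lambda_t(g_\theta)\,g_\theta .$$
*Then*
$$\frac d{dt}\mathbb EN(x(t))=\frac12\,\mathbb E\int Q\big(x(t),v(t,z)\big)\,d\mu(z)\ \in\ \Big[0,\ \frac{m-1}2\max_\theta\|g_\theta\|^2\sum_{i,\theta}a_{i\theta}\Big].$$

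*Proof.* (a) The second derivative at $\tau$ equals $Q(x^{\tau v},\tilde v)$, where $\tilde v_i=v_i/(1+\tau v_i)$. Each $1+\tau v_i$ lies in $[e^{-2\eta},e^{2\eta}]$, and
$$\tilde v_i-\tilde v_j=\frac{v_i-v_j}{(1+\tau v_i)(1+\tau v_j)}.$$
So in (2), $N$ changes by a factor of at most $e^{2\eta}$, each $w_iw_j$ by at most $e^{8m\eta}$, and each squared difference by at most $e^{8\eta}$. Finally, $8m+10\le12m$.

(b) The $x_i$ are positive square-integrable martingales with quadratic covariations $x_ix_j\langle v_i,v_j\rangle\,dt$, and $\nabla N$ is bounded. By Itô's formula, $N(x(t))$ is a martingale plus a process with drift
$$\tfrac12\sum_{i,j}\partial_{ij}N(x)\,x_ix_j\langle v_i,v_j\rangle=\tfrac12\int Q(x,v(t,z))\,d\mu(z).$$
By (2), the drift lies between $0$ and $\frac{m-1}2N(x)\max_\theta\|g_\theta\|^2$, and $N(x)\le\sum_ix_i$. The drift is continuous in $t$ and has an integrable bound on compact intervals, so the claim follows. ∎

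We also use the case $K=2$ in the form
$$\varphi(x,c)=(x^m+c^m)^{1/m}-c .$$
This function is jointly convex. Convexity of $u\mapsto(1+u^m)^{1/m}$ on $[0,1]$ gives $N(x,c)\le\max(x,c)+(2^{1/m}-1)\min(x,c)$. Hence
$$(x-c)_+\le\varphi(x,c)\le\min\{x,\ (x-c)_++x/m\}. \tag{3}$$
Its second derivative in $x$ is
$$\varphi_{xx}(x,c)=(m-1)\,x^{m-2}c^mN(x,c)^{1-2m}\le(m-1)/x .$$
It follows that
$$\varphi_{xx}(x',c')\ge e^{-4m\kappa}\varphi_{xx}(x,c)\qquad\text{whenever }x'/x,\ c'/c\in[e^{-\kappa},e^{\kappa}]. \tag{4}$$

### 8.2 Upper bounds

**Proof of Proposition 2.** Put $m=\lceil4/\delta\rceil\le5/\delta$ and $k_0=\lfloor n/m\rfloor$.

Suppose first that $k_0<40/\delta^3$, so that $n\le205/\delta^4$. Since $\|g_f\|\le4\eta$, (F3) shows that $\mathbb E^{(1-\delta)n}_{g_f}\Psi\le\alpha+2\sqrt n\,\eta\le\alpha+\delta$. By (F2), $\psi_\pi$ has the largest average power among level-$\alpha$ permutation tests, and the constant test $\alpha$ is one of these. This proves the claim in this case. From now on, assume $k_0\ge40/\delta^3$.

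*Step 1: the value function.* Divide the sequence of observations into consecutive blocks of size $m$. Let $\ell_f^{(b)}$ be the product of $f(X_l,Y_l)$ over block $b$. Let $\mathcal S^{(b)}$ be the $\sigma$-field of events that depend on block $b$ and are invariant under permutations of its $Y$-values, and let $\mathcal S_k=\sigma(\mathcal S^{(1)},\dots,\mathcal S^{(k)})$. Under the reference law, conditioning a function of the first $k$ blocks on $\mathcal S_k$ averages it over permutations within blocks. Define
$$\nu_f=\pi_f\,\Lambda_t(g_f)\prod_{b=1}^k\ell_f^{(b)},\qquad L=L_{k,t}=\sum_f\nu_f,$$
$$J_k(t)=\mathbb E\min_{c\ge0}\big[\alpha c+\mathbb E\{\varphi(L,c)\mid\mathcal S_k\}\big].$$
Taking $c=0$ shows that $J_k(t)\in[0,1]$.

The derivative in $c$ of the expression in square brackets is
$$\alpha-1+\mathbb E\big[\{1+(L/c)^m\}^{-(m-1)/m}\,\big|\,\mathcal S_k\big]. \tag{5}$$
It increases strictly and continuously from $\alpha-1$ to $\alpha$. The minimiser $c_*=c_*(k,t)$ is therefore unique, positive and $\mathcal S_k$-measurable. It is integrable, since $\alpha c_*\le\mathbb E(L\mid\mathcal S_k)$.

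Apply Lemma 11(b) conditionally on the observations, with $x=(L,c)$ and zero signal in the second coordinate. For any positive, integrable, $\mathcal S_k$-measurable $c$, we obtain
$$\frac d{dt}\mathbb E\{\varphi(L_{k,t},c)\mid\mathcal S_k\}=\frac12\,\mathbb E\Big\{\varphi_{xx}(L,c)\Big\|\sum_f\nu_fg_f\Big\|^2\,\Big|\,\mathcal S_k\Big\}.$$
The right-hand side lies between $0$ and $\frac{m-1}2\max_f\|g_f\|^2\,\mathbb E(L\mid\mathcal S_k)$, and this bound depends on neither $c$ nor $t$. Hence the $J_k$ are non-decreasing, with a common Lipschitz constant.

For $s>t$ we have $J_k(s)\le\mathbb E\{\alpha c_*(k,t)+\varphi(L_{k,s},c_*(k,t))\}$, with equality at $s=t$. So wherever the derivative exists,
$$J_k'(t)\le D_k(t):=\frac12\,\mathbb E\Big\{\varphi_{xx}(L,c_*)\Big\|\sum_f\nu_fg_f\Big\|^2\Big\}. \tag{6}$$

*Step 2: the information in one block.* Consider a single block, with observations labelled $1,\dots,m$, invariant $\sigma$-field $\mathcal S'$ and likelihoods $\ell_f$. Put $\bar\ell_f=\mathbb E(\ell_f\mid\mathcal S')$. We claim that for fixed real numbers $(\nu_f)$,
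$$\mathbb E\Big\{\sum_f\nu_f(\ell_f-\bar\ell_f)\Big\}^2\ge(m-1)\Big\|\sum_f\nu_fg_f\Big\|^2. \tag{7}$$
Let $h=\sum_f\nu_fg_f$ and
$$\xi=\sum_{i=1}^mh(X_i,Y_i)-\frac1m\sum_{i,j=1}^mh(X_i,Y_j).$$
Then $\mathbb E(\xi\mid\mathcal S')=0$. Therefore
$$\mathbb E\{(\ell_f-\bar\ell_f)\xi\}=\mathbb E_f\xi=(m-1)\langle f-f_X\otimes f_Y,h\rangle=(m-1)\langle g_f,h\rangle .$$
Because $h$ has zero marginals, the $m^2$ variables $h(X_i,Y_j)$ are orthogonal under the reference law. Hence
$$\mathbb E\xi^2=\big\{m(1-1/m)^2+m(m-1)/m^2\big\}\|h\|^2=(m-1)\|h\|^2 .$$
The Cauchy–Schwarz inequality now gives (7).

*Step 3: adding a block.* Fix $k$ and $t$, and let $\ell_f,\bar\ell_f,\mathcal S'$ refer to block $k+1$. Let $\mathcal G$ be the $\sigma$-field generated by the first $k$ blocks and $Z_t$. Put
$$L'=\sum_f\nu_f\ell_f=L_{k+1,t},\qquad\bar L=\sum_f\nu_f\bar\ell_f,\qquad c'=c_*(k+1,t).$$
With $\kappa=2m\eta$, both $\ell_f$ and $\bar\ell_f$ lie in $[e^{-\kappa},e^\kappa]$. So do $L'/L$ and $\bar L/L$.

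The conditional law of $L$ given $\mathcal S_{k+1}$ equals its conditional law given $\mathcal S_k$. Also, (5) is monotone in $L/c$. So the derivative (5) for $L'$ is non-negative at $c=e^\kappa c_*$ and non-positive at $c=e^{-\kappa}c_*$. Thus $c'/c_*\in[e^{-\kappa},e^\kappa]$.

Taylor's theorem and (4) now give
$$\varphi(L',c')\ge\varphi(\bar L,c')+\varphi_x(\bar L,c')(L'-\bar L)+\tfrac12e^{-4m\kappa}\varphi_{xx}(L,c_*)(L'-\bar L)^2 .$$
The linear term has mean zero given $\mathcal G$ and $\mathcal S'$. By (7), applied conditionally on $\mathcal G$, the last term has expectation at least $(m-1)e^{-4m\kappa}D_k(t)$.

For the first term, note that $\mathbb E(\bar L\mid\mathcal G)=L$. Moreover, $\bar c:=\mathbb E(c'\mid\mathcal G)$ is $\mathcal S_k$-measurable, because $c'$ is measurable with respect to $\mathcal S_k$ and $\mathcal S'$, and $\mathcal S'$ is independent of $\mathcal G$. By joint convexity of $\varphi$ and Jensen's inequality,
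$$\mathbb E\{\alpha c'+\varphi(\bar L,c')\}\ge\mathbb E\{\alpha\bar c+\varphi(L,\bar c)\}\ge J_k(t).$$
We have $4m\kappa=8m^2\eta\le\delta/4$. Combining these bounds with (6), for almost every $t$,
$$J_{k+1}(t)-J_k(t)\ge\gamma J_k'(t),\qquad\text{where }\gamma=(m-1)e^{-\delta/4}.$$

*Step 4: conclusion.* Since $m-1\ge(1-\delta/4)m$ and $mk_0\ge(1-\delta/4)n$,
$$(1-\delta/4)\gamma k_0\ge(1-\delta/4)^4n\ge(1-\delta)n .$$
Lemma 10(a) therefore gives $J_{k_0}(0)\ge J_0((1-\delta)n)-\delta/2$. By (3) and (F2),
$$J_0((1-\delta)n)\ge\sum_f\pi_f\,\mathbb E_{g_f}^{(1-\delta)n}\Psi .$$
Now consider the test that uses the first $k_0$ blocks and compares $L_{k_0,0}$ with its distribution under permutations within blocks. By (F2) and (3), its average power is at least $J_{k_0}(0)-1/m\ge J_{k_0}(0)-\delta/4$. It satisfies (1), so the average power of $\psi_\pi$ is at least as large. ∎

**Proof of Theorem 1.** The tests that satisfy (1) $\mu^n$-almost everywhere form a convex weak*-compact subset of $L^\infty(\mu^n)$. Apply (F1) with
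$$A_f(\psi)=\mathbb E_f\psi-\mathbb E_{g_f}^{(1-\delta)n}\Psi .$$
By Proposition 2, some $\psi$ in this set has $A_f(\psi)\ge-\delta$ for all $f\in\mathcal F_\eta$. Redefine $\psi$ to be zero on the permutation-invariant null set where (1) fails. Then (1) holds everywhere, and no $\mathbb E_f\psi$ changes. ∎

### 8.3 Lower bounds

We first compare a single observation with white noise.

**Lemma 12.** *Let $m\ge3$ and $\eta\le1/2$. Let $(f_\theta)$ be a finite family in $\mathcal F_\eta$, and let $(a_{i\theta})$ be a non-negative matrix with no zero row. Put*
$$x_i^{(k)}(t)=\sum_\theta a_{i\theta}\,\Lambda_t(f_\theta-1)\prod_{l=1}^kf_\theta(X_l,Y_l),\qquad I_k(t)=\mathbb EN\big(x^{(k)}(t)\big).$$
*Then the $I_k$ are non-decreasing, have a common Lipschitz constant, and satisfy*
$$e^{-12m\eta}I_k'\le I_{k+1}-I_k\le e^{12m\eta}I_k' .$$

*Proof.* Apply Lemma 11(b) conditionally on the first $k$ observations. This gives the first two claims, and
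$$I_k'(t)=\frac12\,\mathbb E\int Q\big(x^{(k)}(t),v(z)\big)\,d\mu(z),$$
where each $v_i$ is a random convex combination of the functions $f_\theta-1$. Thus $|v_i|\le\eta$ and $\int v_i\,d\mu=0$. With the same $v$, we have
$$x_i^{(k+1)}(t)=x_i^{(k)}(t)\{1+v_i(X_{k+1},Y_{k+1})\}.$$
Expand $N(x^{(k+1)}(t))$ to second order about $x^{(k)}(t)$, and integrate over $(X_{k+1},Y_{k+1})$. The linear term vanishes, and Lemma 11(a) bounds the remainder above and below as claimed. ∎

**Proof of Theorem 3.** If $n<40/\delta^3$, then (F3) gives $\mathbb E_f\psi\le\alpha+\delta$, and we take $\Psi\equiv\alpha$. So assume $n\ge40/\delta^3$, and put $t=(1+\delta)n$.

For a prior $\pi$, let $\Lambda_\pi=\sum_f\pi_f\Lambda_t(f-1)$. By (F1) and (F2), it suffices to prove that for every $\pi$ and every $c\ge0$,
$$\mathbb E(\psi L_\pi)\le\alpha c+\mathbb E(\Lambda_\pi-c)_++\delta .$$
This is trivial for $c=0$. For $c>0$, take $m=\lceil4/\delta\rceil$, so that $12m\eta\le\delta/4$. Apply Lemma 12 with two rows: the first is $\pi$, and the second puts mass $c$ on the density $1$. By (3), $J_k=I_k-c$ takes values in $[0,1]$. Lemma 10(b) applies with $\gamma=e^{\delta/4}$, and $(1+\delta/4)e^{\delta/4}\le1+\delta$. Using (3) twice,
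$$\mathbb E(\psi L_\pi)-\alpha c\le\mathbb E(L_\pi-c)_+\le J_n(0)\le J_0(t)+\frac\delta2\le\mathbb E(\Lambda_\pi-c)_++\frac{3\delta}4 .\qquad∎$$

**Proof of Theorem 5.** If $n<40/\delta^3$, let the new rule ignore its data and sample from the law of the given rule under $f=1$. Both claims then follow from (F3). So assume $n\ge40/\delta^3$.

Apply (F1) to the set of rules in the target experiment. The functionals are indexed by pairs $\theta=(f_\theta,U_\theta)$ with $f_\theta\in\mathcal F_\eta$ and $U_\theta\subseteq[K]$. Each is the probability that the new output lies in $U_\theta$, minus the same probability for the given rule. The infimum over $\theta$ is minus the largest total variation distance between the two outputs.

Fix a prior $\pi$ on such pairs and put $a_{i\theta}=\pi_\theta\mathbb 1\{i\in U_\theta\}$. Delete any zero rows; if none remain, there is nothing to prove. In the notation of Lemma 12, the largest value of $\sum_\theta\pi_\theta\mathbb P_{f_\theta}(\text{output}\in U_\theta)$, over rules based on $k$ observations and white noise of length $t$, is
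$$B_k(t)=\mathbb E\max_ix_i^{(k)}(t)\le1 .$$
It therefore suffices to show that
$$B_0((1-\delta)n)-\delta\le B_n(0)\le B_0((1+\delta)n)+\delta. \tag{8}$$

Take $m=\lceil4(\log K)/\delta\rceil$. Then $3\le m\le6(\log K)/\delta$, so $12m\eta\le\delta/4$. Put $J_k=K^{-1/m}I_k$. Since $\max_ix_i\le N(x)\le K^{1/m}\max_ix_i$ and $K^{-1/m}\ge1-\delta/4$, we have $0\le J_k\le1$ and $B_k-\delta/4\le J_k\le B_k$. By Lemma 12, we may apply Lemma 10(a) with $\gamma=e^{-\delta/4}$ and Lemma 10(b) with $\gamma=e^{\delta/4}$. Together these give (8). ∎

### 8.4 Adaptation

**Proof of Theorem 7.** Put $\delta=\epsilon/5$ and $\eta=\delta^3/800$. By the lower bound in (A1), there is $\zeta>0$ with the following property. If $(p,q),(p',q')\in\mathcal Q$ satisfy $\|p-p'\|_\infty,\|q-q'\|_\infty\le\zeta$, and $\|g\|_\infty\le\zeta$, then
$$\Big\|\frac{p\otimes q+g}{p'\otimes q'}-1\Big\|_\infty\le\eta. \tag{9}$$
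Taking $g=0$ gives $p'\otimes q'\le p\otimes q/(1-\delta)$. So by rescaling and adding independent Gaussian noise, the experiment $(p',q')$ of length $t$ can simulate the experiment $(p,q)$ of length $(1-\delta)t$. Hence
$$\Gamma_t^{p',q'}(G,\alpha)\ge\Gamma^{p,q}_{(1-\delta)t}(G,\alpha). \tag{10}$$
Call $g\in\mathcal K$ *large* if $\|g\|_\infty>\zeta$, and *small* otherwise.

*Large interactions.* The closure of $\mathcal K$ is compact in $L^\infty$, so there is $c>0$ with $\|g\|\ge c$ for every large $g$. Choose large $h_1,\dots,h_R$ such that every large $g$ is within $c/2$ of some $h_j$ in $L^2$. For that $j$ we have $\langle g,h_j\rangle\ge c^2/2$. We use bounded versions of the $h_j$.

Group $\lfloor\delta n\rfloor$ observations into disjoint pairs. For each pair $(X,Y),(X',Y')$, compute
$$\tfrac12\{h_j(X,Y)+h_j(X',Y')-h_j(X,Y')-h_j(X',Y)\}.$$
This is bounded, has mean $\langle g,h_j\rangle$, and changes sign when $Y$ and $Y'$ are swapped. Let $\psi_{\rm large}$ reject if the average over pairs exceeds $c^2/4$ for some $j$. By Hoeffding's inequality, for $n$ sufficiently large, the average of $\psi_{\rm large}$ over all swaps is at most $\delta\alpha$ for every data set, and its power against every large interaction is at least $1-\delta$.

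In the Gaussian experiment $(p,q)$ of length $t=\delta n$, the statistic $Z_t(h_j)/t$ has mean $\langle g,h_j\rangle$ and variance at most $\|h_j\|_\infty^2/t$. The same threshold therefore gives a test $\Psi_{\rm large}$ with level $\delta\alpha$ and power at least $1-\delta$ against every large $g$, for $n$ sufficiently large, uniformly over $\mathcal Q$.

*Estimating the marginals.* By compactness, pairs in $\mathcal Q$ that are sufficiently close in $L^2$ are within $\zeta$ in the supremum norm. Fix a sufficiently fine finite $L^2$-net of $\mathcal Q$. Using another $\lfloor\delta n\rfloor$ observations, let $(\hat p,\hat q)$ minimise, over the net, the sample average of
$$\int p'^2\,d\mu_X-2p'(X_l)+\int q'^2\,d\mu_Y-2q'(Y_l).$$
The summands are bounded. Their mean is the squared $L^2$ distance from $(p',q')$ to the true pair $(p,q)$, plus a constant. So for $n$ sufficiently large, uniformly over $\mathcal Q$, the estimate $(\hat p,\hat q)$ is within $\zeta$ of $(p,q)$ in the supremum norm with probability at least $1-\delta$.

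*Proof of (i).* There remain $n'\ge(1-2\delta)n$ observations. For each $(p',q')$ in the net, apply Theorem 1 with reference measure $(p'\otimes q')\mu$, taking $\Psi$ to be a minimax test against $G$. This gives a permutation test $\psi_{p',q'}$ based on those $n'$ observations.

Suppose that $(p,q)$ is within $\zeta$ of $(p',q')$ and that $g\in G$ is small. By (9), the density of the data relative to the new reference measure is within $\eta$ of one, and its interaction is $g/(p'\otimes q')$. By Theorem 1 and (10),
$$\mathbb E_{p\otimes q+g}\,\psi_{p',q'}\ge\Gamma^{p',q'}_{(1-\delta)n'}(G,\alpha)-\delta\ge\Gamma^{p,q}_{(1-4\delta)n}(G,\alpha)-\delta .$$

Now let $\psi=\max\{\psi_{\rm large},(1-\delta)\psi_{\hat p,\hat q}\}$. Consider the subgroup generated by the swaps above and the permutations of the last $n'$ observations. It leaves $(\hat p,\hat q)$ fixed, so the average of $\psi$ over this subgroup is at most $\delta\alpha+(1-\delta)\alpha=\alpha$. Thus $\psi$ satisfies (1). Its power is at least $1-\delta$ for large $g$, and at least $\Gamma^{p,q}_{(1-4\delta)n}(G,\alpha)-3\delta$ for small $g\in G$. This proves (i).

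*Proof of (ii).* Apply Theorem 3 with reference measure $(p\otimes q)\mu$. By (9), it gives a level-$\alpha$ Gaussian test $\Psi$ of length $(1+\delta)n$ whose power at each small $g$ is at least $\mathbb E_{p\otimes q+g}\psi-\delta$. Compute $\Psi_{\rm large}$ from an independent observation of length $\delta n$. Then $\max\{\Psi_{\rm large},(1-\delta)\Psi\}$ has level $\alpha$, uses total length $(1+2\delta)n$, and has power at least $\inf_g\mathbb E_{p\otimes q+g}\psi-2\delta$ throughout $G$. This proves (ii). ∎
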